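# Yau's scalar curvature integral: faster divergence, and the sharp volume threshold in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we construct complete metrics of positive Ricci curvature on $\mathbb R^n$ whose normalized scalar curvature integral grows at least like $R/\log^2R$. Other metrics in the same family have divergent normalized integral and volume growth arbitrarily close to Euclidean. In dimension three this volume condition is optimal: we prove Naber's conjectured $L^1$ curvature bound for noncollapsed three-manifolds with a lower Ricci bound.

## 1. Introduction

For a complete manifold $(M^n,g)$ put
$$Q(p,R)=R^{2-n}\int_{B(p,R)}\mathrm{Scal}\,dV.$$
Yau [Y, Problem 9] asked whether $\mathrm{Ric}\ge0$ implies $\limsup_{R\to\infty}Q<\infty$.

**Known counterexamples.** Hao and Zhu [HZ] constructed a metric on $\mathbb R^3$ with $\mathrm{Ric}>0$ and $\limsup Q=\infty$. Independently, Xu [X2] obtained $\lim Q=\infty$; his proof gives $Q\ge cR^{1/32}$. For $n\ge4$, Cheng [Ch] constructed slowly collapsing examples with $\mathrm{Ric}\ge0$, a pole, and $Q\to\infty$. All these examples have asymptotic volume ratio $\mathrm{AVR}=0$.

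**Known upper bounds.** Naber [Na, Conjecture 2.18] conjectured that lower bounds for $\mathrm{Ric}$ and for $\mathrm{Vol}\,B(p,1)$ give an upper bound for $\int_{B(p,1)}\mathrm{Scal}$. Petrunin [P] proved such a bound under a lower sectional curvature bound, and Jiang and Liu [JL] recently settled the Kähler case. In general, Jiang and Naber bound $\int|\mathrm{Ric}|^s$ for $s<1$; see [Na, Theorem 2.17]. For three-manifolds with $\mathrm{Ric}\ge0$, the previous bounds require an extra hypothesis, such as a pole [X1] or two-sided positive scalar curvature bounds [MW], or else a weight in the integral [CXZ].

Our first result strengthens the theorems of Hao–Zhu and Xu.

**Theorem 1.** *Let $n\ge3$, and let $h:(0,\infty)\to(0,\infty)$ be smooth and concave, with $h'>0$ and $h(1)\le1$. There is a complete metric on $\mathbb R^n$ with $\mathrm{Ric}>0$ such that, for every $p$ and all large $R$,*
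$$cR^{n-1}h(R)\le \mathrm{Vol}\,B(p,R)\le CR^{n-1}h(R),\qquad Q(p,R)\ge c\,\frac{\bar R}{h(\bar R)},\qquad \bar R=\frac R{\log^2R}.$$
*The constants $c,C>0$ depend only on $n$.*

Three choices of $h$ are of particular interest.

* **(a)** For $h=t/(1+t)$ we get $Q\ge cR/\log^2R$. This raises Xu's exponent $1/32$ to $1-o(1)$, with $\mathrm{Ric}>0$ in every dimension.
* **(b)** Let $\omega>0$ be any function tending to $0$. Take $h(t)=\int_0^tk$, where $k\le1$ is smooth, decreases to $0$, and eventually exceeds $\sqrt\omega$. Then $Q\to\infty$, although $\mathrm{Vol}\,B(p,R)\ge\omega(R)R^n$ for large $R$.
* **(c)** For $h=\alpha t$ with $0<\alpha\le1$ we get $\mathrm{AVR}\asymp\alpha$ and $\liminf Q\ge c/\mathrm{AVR}$. So the three-dimensional bound $8\pi$ conjectured in [MW] fails even with Euclidean volume growth.

Our second result is Naber's conjecture in dimension three.

**Theorem 2.** *If $(M^3,g)$ is complete, $\mathrm{Ric}\ge-2g$ and $\mathrm{Vol}\,B(p,1)\ge v>0$, then*
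$$\int_{B(p,1)}|\mathrm{Rm}|\,dV\le C(v).$$

Rescaling Theorem 2 and using (b), we find exactly which lower bounds on volume growth imply Yau's bound.

**Corollary 3.** *A complete three-manifold with $\mathrm{Ric}\ge0$ and $\mathrm{AVR}>0$ satisfies $Q(p,R)\le C(\mathrm{AVR})$ for all $p$ and $R$. For a positive function $\omega$, the conditions $\mathrm{Ric}\ge0$ and $\mathrm{Vol}\,B(p,R)\ge\omega(R)R^3$ for large $R$ force $\limsup Q<\infty$ if and only if $\omega\not\to0$.*

We do not prove Naber's conjecture for $n\ge4$, and we do not know whether the rate in (a) is optimal.

**Methods.** As in [HZ, X2, Ch], the curvature of our examples concentrates along a very long rotation axis. The new point is an ansatz in which Ricci positivity follows from linear inequalities.

For Theorem 2 we run the Ricci flow. Total scalar curvature is lost at a rate controlled by $\lambda\,\mathrm{Scal}$, where $\lambda$ is the least Ricci eigenvalue. We bound $\lambda$ linearly by the entropy production of the initial metric at any two separated points. This step is inspired by the sharp cone-splitting of Cheeger–Jiang–Naber [CJN]. At almost Euclidean scales the Bianchi identity supplies the two points, and at the other scales the neck decomposition of [CJN] does. Entropy production is summable over scales, which bounds the total loss.

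## 2. The examples

The notation of this section is independent of the later ones. Put $m=n-1$. Let $\Omega=\{(x,y)\in\mathbb R^{m-1}\times\mathbb R:y\ge\varphi(x)\}$ with $\varphi$ smooth and convex, and let $\Sigma=\partial\Omega$. Write $\Omega_R,\Sigma_R$ for their intersections with the Euclidean $R$-ball about $0$.

**Proposition 2.1.** *Let $u\in C^\infty(\Omega)$ be positive in the interior and zero on $\Sigma$. Suppose $\nabla^2u<0$ and $|\nabla u|\le\frac12$ on all of $\Omega$. Then $\mathbb R^n$ has a complete metric with $\mathrm{Ric}>0$ such that, for every $p$ and large $R$,*
$$c\int_{\Omega_{R/2}}u\le \mathrm{Vol}\,B(p,R)\le C\int_{\Omega_{3R}}u+C,\qquad 
\int_{B(p,R)}\mathrm{Scal}\ge2\pi\int_{\Sigma_{R/4}}\frac1{|\nabla u|}-CR^{n-2}.$$
*Here $c,C$ depend only on $n$.*

*Proof.* **Step 1: a linear condition.** Put $k=2m-2$. For $W=e^{k\phi}$ consider
$$g=g_B+a^2d\theta^2,\qquad g_B=e^{2\phi}g_E,\qquad a=e^{m\phi}u,\qquad\theta\in\mathbb R/2\pi\mathbb Z.$$
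Its Ricci tensor is $\mathrm{Ric}_B-\nabla_B^2a/a$ on the base and $-\Delta_Ba/a$ on the circle, with no mixed terms. The conformal change formulas give
$$\mathrm{Ric}|_{T\Omega}=\frac{\mathcal A(W)}{uW}+\big(k^2-(m-1)(m-2)\big)d\phi^2,\qquad \mathrm{Ric}(e_\theta,e_\theta)=\frac{e^{-2\phi}\mathcal B(W)}{uW},$$
where, with Euclidean derivatives,
$$\mathcal A(W)=-W\nabla^2u-u\nabla^2W-\tfrac12(dW\otimes du+du\otimes dW)-\tfrac1k\operatorname{div}(u\nabla W)g_E,$$
$$\mathcal B(W)=-W\Delta u-\tfrac mk\operatorname{div}(u\nabla W)-\langle\nabla W,\nabla u\rangle.$$
The coefficient of $d\phi^2$ is positive. Both operators are linear in $W$, and $\mathcal A(1),\mathcal B(1)>0$.

**Step 2: lengthening the axis.** By concavity, $du\ne0$ on $\Sigma$. Choose a neighborhood $N\subset\{y<\varphi+1\}$ of $\Sigma$ so thin that:

* $u\le\frac14$ and $du\neq0$ on $N$;
* $\int_N|\nabla u|^{-4}\le1$;
* the integral of $|\nabla u|^{-1}$ over the part of any vertical line lying in $N$ is at most $1$.

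Choose a locally finite family $\chi_j$, $j\ge1$, of squares of smooth functions compactly supported in $N$, with $\sum\chi_j\le2(|\nabla u|^{-2}-1)$ and equality on $\Sigma$.

For $0<\nu\le\frac12$ put $\delta=2^{-1/\nu}$ and $F=F_\nu(u)=1-(u+\delta)^\nu$. On $N$ we have $0<F\le\frac12$, with $F=\frac12$ on $\Sigma$. Moreover $F'<0$, $uF\le\nu$, $|uF'|\le\nu$, and
$$J:=-(uF')'=\nu(u+\delta)^{\nu-2}(\delta+\nu u)\ge\nu^2(u+\delta)^{\nu-1}.$$
For fixed $\chi=\chi_j$, uniformly in $\nu$,
$$\mathcal A(\chi F)=\chi J\big(du^2+\tfrac1k|\nabla u|^2g_E\big)-\chi F\nabla^2u+O(\nu+F\sqrt\chi),$$
$$\mathcal B(\chi F)=\chi\big(\tfrac mkJ-F'\big)|\nabla u|^2-\chi F\Delta u+O(\nu+F\sqrt\chi).$$
The explicit terms are nonnegative. Fix $\eta>0$. Where $\min(F,\chi)\le\eta$, the error is $O(\nu+\sqrt\eta)$. Elsewhere $u+\delta\le e^{-\eta/\nu}$, so $\chi J\to\infty$ uniformly as $\nu\to0$. Hence the negative parts of both expressions tend uniformly to $0$.

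We can therefore choose $\nu_j$ so that $f_j=\chi_jF_{\nu_j}$ satisfies
$$\mathcal A(f_j)\ge-2^{-j-1}\mathcal A(1),\qquad \mathcal B(f_j)\ge-2^{-j-1}\mathcal B(1),\qquad u|\nabla f_j|\le2^{-j}.$$
Set $W=1+\sum f_j$. Then $\mathcal A(W),\mathcal B(W)>0$ on $\Omega$. Thus $\mathrm{Ric}>0$ over the interior, and $\nabla_B^2a<0$ along $\Sigma$.

Also $W=1$ off $N$, and $1\le W\le|\nabla u|^{-2}$ on $N$, with $W=|\nabla u|^{-2}$ on $\Sigma$. Consequently $|\nabla a|_B\le2$ everywhere, and
$$|\nabla a|_B=1,\qquad dA_B=|\nabla u|^{-1}dA_E\qquad\text{on }\Sigma.\tag{2.1}$$

**Step 3: smoothing the axis.** In Fermi coordinates $(r,z)$ along $\Sigma$, write $g_B=dr^2+\gamma(r,z)$ and $a=re^{b(r,z)}$. By (2.1), $b(0,z)=0$. Since $\nabla_B^2a<0$ on $\Sigma$, we have $b_r<0$ and $\gamma_r<0$ near $\Sigma$.

For a small positive function $\epsilon(z)$ put $\varrho=\sqrt{r^2+\epsilon^2}$ and $\sigma=\varrho-\epsilon$, and consider
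$$dr^2+\gamma(\sigma,z)+r^2e^{2b(\sigma,z)}d\theta^2.$$
Since $\sigma$ is a smooth function of $(r^2,z)$ vanishing at $r=0$, this metric is smooth when $(r,\theta)$ are read as polar coordinates.

We have $\sigma_r/r=1/\varrho$ and $\sigma_{rr}\ge0$. If $|\epsilon|_{C^2}\le1$, then $\sigma_{rz}$, $\sigma_{zz}$ and $r^{-1}\partial_z[b(\sigma,z)]$ are $O(1+|d\epsilon|/\varrho)$, locally uniformly in $z$. Up to an error of this size, the Ricci tensor is block diagonal. Its radial, tangential and circle blocks are
$$-b_r\Big(\sigma_{rr}+\frac2\varrho\Big)-\frac{\sigma_{rr}}2\operatorname{tr}\gamma_r,\qquad -\frac12\Big(\sigma_{rr}+\frac1\varrho\Big)\gamma_r,\qquad -b_r\Big(\sigma_{rr}+\frac2\varrho\Big)-\frac{\operatorname{tr}\gamma_r}{2\varrho}.$$
Each is at least $c(z)/\varrho$, with $c(z)$ locally bounded away from $0$. So $\mathrm{Ric}>0$ on a fixed neighborhood $N'\subset N$ of $\Sigma$, for all $\epsilon$ small in the Whitney $C^2$ topology.

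Interpolate from $\sigma$ to $r$ with a fixed cutoff supported in $N'$ and equal to $1$ near $\Sigma$. On the transition region the metric tends to that of Step 2 in $C^2$ as $\epsilon\to0$. So $\mathrm{Ric}>0$ everywhere for Whitney-small $\epsilon$.

We keep the names $g_B,a$ for the new data. If $N'$ is thin and $\epsilon$ small, they have changed by factors between $\frac12$ and $2$, we have $|\nabla a|_B\le3$, and (2.1) still holds. The manifold obtained by collapsing the circles over $\Sigma$ is $\mathbb R^{m-1}\times\mathbb R^2$.

**Step 4: estimates.** The projection $\Pi$ to $\Omega$ is proper and $g_B\ge g_E/2$, so $g$ is complete. Any point of $\Omega$ is joined vertically, with bounded $g_B$-length, to the convex set $\{y\ge\varphi+1\}$, on which $g_B=g_E$. Paths from the axis can be taken with $\theta$ constant. Hence
$$\Pi^{-1}(\Omega_{R/2})\subset B(p,R)\subset\Pi^{-1}(\Omega_{3R})$$
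for large $R$. The volume density lies between $cu$ and $CW^2u$, which gives the volume bounds.

Let $0\le\xi\le1$ equal $1$ on $\Omega_{R/4}$ and $0$ off $\Omega_{R/2}$, with $|\nabla\xi|\le C/R$. Since $\mathrm{Scal}\ge\mathrm{Ric}(e_\theta,e_\theta)>0$,
$$\int_{B(p,R)}\mathrm{Scal}\ge-2\pi\int_\Omega\xi\,\Delta_Ba\,dV_B=2\pi\int_\Sigma\xi\,dA_B+2\pi\int_\Omega\langle\nabla\xi,\nabla a\rangle_B\,dV_B.$$
The last term is $O(R^{m-1})$. Now use (2.1). ∎

**Proof of Theorem 1.** Take $\varphi(x)=\varphi_0(|x|)$, where $\varphi_0$ is even and
$$\varphi_0(0)=-1,\qquad\varphi_0''(t)=(1+t^2)^{-1/2}\log^{-2}(2+t^2).$$
Then $\nabla^2\varphi>0$ and $\Lambda=\sup\varphi_0'<\infty$. Put $\ell=y-\varphi(x)$.

Let $\mu(X)=\inf\{s>0:X/s\in\Omega\}$ be the gauge of $\Omega$. It is convex, smooth where positive, and zero on $\{y\ge\Lambda|x|\}$. Put $u_0=\psi(\mu)$, where $\psi$ is smooth, concave and nonincreasing, equal to $\frac12$ near $0$ and to $1-t$ near $1$.

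Both $\ell$ and $u_0$ are smooth concave defining functions of $\Omega$, so $\rho=\ell/u_0$ is smooth and positive. Differentiating along rays from $0$ shows that on $\Sigma$
$$\rho=|x|\varphi_0'-\varphi_0=1+\int_0^{|x|}t\varphi_0''(t)\,dt.$$
Thus $\rho\ge1$ on $\Sigma$, and $\rho\asymp|x|/\log^2|x|$ there for large $|x|$.

Put $w=u_0h(\ell/u_0)$. As a function of $(\ell,u_0)$ this is concave, with partial derivatives $h'>0$ and $h-\rho h'\ge0$. Hence $\nabla^2w\le h'(\rho)\nabla^2\ell$, which is negative except in the vertical direction. Also $\partial_yu_0\ge0$, because $u_0$ is concave and nonnegative on vertical rays. So $\partial_yw>0$, and for $\kappa>0$ the function
$$u=\kappa(w+1-e^{-w})$$
has negative definite Hessian. On $\Sigma$,
$$|\nabla u|=2\kappa|\nabla\ell|\,h(\rho)/\rho\le C\kappa.$$
The bound $|\nabla u|\le C\kappa$ extends to $\Omega$ by concavity along the ray in direction $-\nabla u$, which must reach $\Sigma$. Thus Proposition 2.1 applies for small $\kappa$.

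We have $w\le h(2\ell)/2$, with equality on $\{y\ge\Lambda|x|\}$. Therefore $\int_{\Omega_R}u\asymp\kappa R^mh(R)$. Since $h$ increases and $h(t)/t$ does not increase,
$$\int_{\Sigma_{R/4}}|\nabla u|^{-1}\ge c\kappa^{-1}R^{n-2}\,\bar R/h(\bar R).$$
As $\bar R/h(\bar R)\ge1$, a small $\kappa=\kappa(n)$ absorbs the error $CR^{n-2}$. ∎

## 3. Preliminaries for Theorem 2

### 3.1. The flow

We apply the local Ricci flow theorem of Simon and Topping [ST, Theorem 1.1] about each point of $B(p,1)$. After rescaling, covering, and using Bishop–Gromov, it reduces Theorem 2 to the following setting.

The manifold $(M^3,g(0))$ is complete with $\mathrm{Ric}\ge-g(0)$. Its distance and balls are $d$ and $B$; a subscript $t$ refers to $g(t)$. There is a smooth Ricci flow on $B(p,100)\times[0,T]$ with
$$\mathrm{Ric}\ge-g(t),\qquad|\mathrm{Rm}|\le A/t.$$
For $x,y\in B(p,20)$ and $r\le1$, the ball $B_t(x,r)$ is relatively compact, and
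$$d(x,y)-A\sqrt t\le d_t(x,y)\le e^td(x,y),\qquad \mathrm{Vol}_tB_t(x,r)\ge r^3/A.\tag{3.1}$$
Here $A,T$ depend only on $v$. It suffices to bound $\int_{B(p,r_*)}|\mathrm{Rm}|\,dV_0$ for some $r_*(v)>0$.

Constants $c,C$ now depend only on $v$, unless a subscript indicates more. We decrease $T$ freely and work in $B(p,10)$. By the estimates of Shi and Cheeger–Gromov–Taylor, $t^{-1}g(t)$ has uniformly bounded geometry there. Also $dV_t\le C\,dV_0$.

Put
$$P=\mathrm{Ric}+2g\ge g,\qquad S=\operatorname{tr}P=\mathrm{Scal}+6,\qquad V=2|P|^2/S,$$
and let $\lambda\ge1$ be the least eigenvalue of $P$. In dimension three $|\mathrm{Rm}|\le CS$, and $\lambda\le S\le C/t$.

Write $\Box=\partial_t-\Delta$ and $\mathcal L=\Box-\mathrm{Scal}$. For $\phi$ compactly supported in space,
$$\frac d{dt}\int f\phi\,dV_t=\int\big(\phi\,\mathcal Lf+f(\partial_t+\Delta)\phi\big)dV_t.\tag{3.2}$$
Since $\Box S=2|\mathrm{Ric}|^2$, we have $|\Box S-VS|\le CS$. Our convention is that $R_{ijij}$ is a sectional curvature.

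**Lemma 3.1.**

*(a) $-2\lambda\le V-S\le\min\{S,\frac3{5t}\}$.*

*(b) For every symmetric tensor $h$, $\;2R_{ikjl}h_{ij}h_{kl}\le(V+C)|h|^2$.*

*Proof.* We first claim that $\sec\ge-\frac3{10t}$ if $T$ is small. Otherwise, rescale a sequence of violations at times $t_i\to0$. A subsequence converges to a complete flow on $(0,1]$ with $\mathrm{Ric}\ge0$, $|\mathrm{Rm}|\le A/t$, and some sectional curvature at most $-\frac3{10}$ at time $1$.

Let $K_1\le K_2\le K_3$ be the principal sectional curvatures. If $K_1<0$, then $\mathrm{Ric}\ge0$ gives $K_2,K_3\ge|K_1|$. So Hamilton's ODE gives $K_1'=2(K_1^2+K_2K_3)\ge4K_1^2$. The maximum principle for complete flows of bounded curvature [C+, Chapter 12], applied on $[t_0,1]$, yields $K_1\ge-\frac1{4(t-t_0)}$. Letting $t_0\to0$ gives a contradiction.

Let $p_1\le p_2\le p_3$ be the eigenvalues of $P$, and put $e=p_3-p_2-p_1=-2K_1-2$. Then
$$S(V-S)=e^2-4p_1p_2,\qquad -p_1\le e\le\min\{S,\tfrac3{5t}\}.$$
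Since $2p_2\le S$, part (a) follows.

Part (b) is the inequality of Anderson and Chow [AC]; here is a short proof. In a basis diagonalizing $h$, let $\mathcal K$ be the matrix with zero diagonal and off-diagonal entries $R_{ijij}+1$. It suffices to show that its largest eigenvalue $\mu$ satisfies $\mu S\le|P|^2$. With $\mathbf 1=(1,1,1)$,
$$\mathbf 1\cdot\mathcal K\mathbf 1=S,\qquad |P|^2\ge|\mathcal K\mathbf 1|^2=\tfrac14S^2+\tfrac12|\mathcal K|^2.$$
If the other two eigenvalues are nonpositive, then $\mathcal K^2\ge\mu\mathcal K$ and we are done. Otherwise $\operatorname{tr}\mathcal K=0$ gives $|\mathcal K|^2\ge2\mu^2$, and $\frac14S^2+\mu^2\ge\mu S$. ∎

### 3.2. Cutoff functions

**Lemma 3.2.** *If $f$ is $1$-Lipschitz for $d$, there is a continuous function $\tilde f$ on $B(p,10)\times[0,T]$, smooth for $t>0$, with*
$$f\le\tilde f\le f+C\sqrt t,\qquad|\nabla\tilde f|\le C,\qquad|\Delta\tilde f|\le\partial_t\tilde f\le C/\sqrt t.$$

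*Proof.* By (3.1), $f$ oscillates by at most $C\sqrt t$ on $g(t)$-balls of radius $\sqrt t$. For each dyadic time $t_j$, average $f$ with a partition of unity for $g(t_j)$ at scale $c\sqrt{t_j}$. By bounded geometry, the result $f_j$ satisfies
$$|f_j-f|\le C\sqrt t,\qquad|\nabla f_j|\le C,\qquad|\nabla^2f_j|\le C/\sqrt t$$
for $t\in[t_j/2,2t_j]$. Patch these functions with a dyadic partition of unity in time. The time derivative is then $O(t^{-1/2})$. Finally add a large multiple of $\sqrt t$. ∎

Fix a smooth nonincreasing $\chi$, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$, with $\chi'^2\le C\chi$ and $\chi''\ge-C\chi$. Given $K\subset B(p,5)$ and $r\le1$, let $K_r$ be the $r$-neighborhood of $K$, and let $f=d(\cdot,K)$. Put
$$\phi^-=\chi(\tilde f/r),\qquad\phi^+=\chi\big(-\widetilde{(-f)}/r\big).$$
For $t\le cr^2$, both functions equal $1$ on $K$ and are supported in $K_r$. They satisfy
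$$(\partial_t+\Delta)\phi^-\le Cr^{-2}1_{K_r},\qquad(\partial_t+\Delta)\phi^+\ge-Cr^{-2}\phi^+,\qquad|\nabla\phi^\pm|^2\le Cr^{-2}\phi^\pm.\tag{3.3}$$

### 3.3. Entropy of the initial metric

Let $H=H_s(y,\cdot)$ be the heat kernel of the fixed metric $g(0)$. For $s\le1$, the Li–Yau estimates [LY] give
$$cs^{-3/2}e^{-d(y,\cdot)^2/3s}\le H\le Cs^{-3/2}e^{-d(y,\cdot)^2/5s},\qquad I:=\int|\nabla\log H|^2H\,dV_0\le C/s.\tag{3.4}$$
With all tensors taken at time $0$, define
$$D(y,s)=s+\int\Big(|g+2s\nabla^2\log H|^2+4s^2P(\nabla\log H,\nabla\log H)\Big)H\,dV_0,$$
$$N_y(s)=-\int H\log H\,dV_0-\tfrac32\log(4\pi es).$$
Ni's entropy formula [Ni] reads $D/s=-2(sN_y)''+8sI+1$. Thus $-2sN_y+Cs^2$ is convex, with second derivative at least $D/s$. Comparing its first derivative with difference quotients gives
$$\int_0^sD(y,s')\frac{ds'}{s'}\le8\sup_{(0,2s]}|N_y|+Cs\le C\qquad(s\le\tfrac12).\tag{3.5}$$
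The last inequality follows from (3.4).

## 4. Two points control the least Ricci eigenvalue

**Lemma 4.1.** *Let $\Box u=0$, and put $X=\nabla u$, $h=\nabla^2u$, $Y=\mathrm{Ric}(X)$. Then $|Y|\le C|\nabla h|$, and there is a smooth function $E\asymp P(X,X)+|h|^2$ such that*
$$\mathcal LE\le-4\operatorname{div}(hY)-|\nabla h|^2+CE,$$
$$\mathcal L|X|^2\le-cE+6|X|^2,\qquad\mathcal Lu^2\le-2|X|^2+3u^2.$$

*Proof.* In an evolving orthonormal frame, the standard evolution equations are
$$\Box X=0,\qquad\Box h_{ij}=2R_{ikjl}h_{kl},\qquad\Box R_{ij}=2R_{ikjl}R_{kl}.$$
By Lemma 3.1(b),
$$\Box|h|^2\le-2|\nabla h|^2+(2V+C)|h|^2.\tag{4.1}$$
In particular, $\mathcal L|h|^2\le-2|\nabla h|^2+CS|h|^2$.

Put $\rho=\frac1{10}+tS$, so that $\frac1{10}\le\rho\le C$. Since $V\le2S$,
$$\frac{\Box\rho}\rho\ge V+\frac{S-V/10}\rho-C\ge V+\frac{4S}{5\rho}-C.$$
Let $F=|h|^2/\rho$. The gradient terms in $\Box F$ combine to $-\frac2\rho|\nabla h-h\otimes\nabla\log\rho|^2\le0$. Lemma 3.1(a) gives $(V-S)\rho\le\frac7{10}S$. Hence (4.1) yields
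$$\mathcal LF\le\Big(V-S-\frac{4S}{5\rho}+C\Big)F\le-cS|h|^2+C|h|^2.\tag{4.2}$$

Next, using $(\nabla_kR_{ij})X_j=\nabla_kY_i-R_{ij}h_{kj}$, we compute
$$\mathcal L\big(\mathrm{Ric}(X,X)\big)=(2R_{ikjl}R_{kl}-\mathrm{Scal}\,R_{ij})X_iX_j-4\operatorname{div}(hY)+4\langle\operatorname{div}h,Y\rangle+2R_{ij}h_{ki}h_{kj}.$$
Work in a Ricci eigenbasis, and let $K_i$ be the curvature of the plane $e_i^\perp$. With $\{i,j,k\}=\{1,2,3\}$, the first term on the right is
$$-4\sum_iK_jK_kX_i^2\le2\sum_i(K_j^2+K_k^2)X_i^2=|\mathrm{Rm}(\cdot,\cdot)X|^2\le4|\nabla h|^2.$$
The last step is the Ricci identity, which also gives $|Y|\le C|\nabla h|$. Finally,
$$\mathcal L|X|^2=-2|h|^2-S|X|^2+6|X|^2.\tag{4.3}$$
Therefore
$$\mathcal L\big(P(X,X)\big)\le-4\operatorname{div}(hY)+C\big(|\nabla h|^2+S|h|^2+|X|^2\big).$$
Take $E=P(X,X)+C'|h|^2+C''F$. First choose $C'$ large to absorb $|\nabla h|^2$. Then choose $C''$ large to absorb $S|h|^2$, using (4.2). This proves the first inequality. The second follows from (4.3), and the third from $\mathrm{Scal}\ge-3$. ∎

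**Proposition 4.2.** *There are $a,\tau_0\in(0,\frac12)$, depending only on $v$, with the following property. Let $L\ge1$, $x\in B(p,1)$ and $r\le\frac1{10L}$. Let $y,z\in B(x,Lr)$ satisfy $d(y,z)\ge r$. Then, for $0<t\le\tau_0r^2$,*
$$t\int_{B(x,r)}\lambda\,dV_t\le C_Lr^3\big(D(y,ar^2)+D(z,ar^2)\big).$$

*Proof.* Write $s=ar^2$, $\mathcal D=D(y,s)+D(z,s)$, and $d_y=d(y,\cdot)$.

**Step 1: a nonconstant solution.** Put $u_0=\log H_s(z,\cdot)-\log H_s(y,\cdot)$. By (3.4) and $d_y^2\ge r^2/2-d_z^2$,
$$u_0\ge\frac1{10a}-C-\frac{d_z^2}s.$$
Fix $a$ so small that $u_0\ge2-d_z^2/s$. By symmetry, $u_0\le-2+d_y^2/s$.

Solve $\Box u=0$ on a smooth domain between $B(x,4)$ and $B(x,5)$, with initial and boundary values $u_0$. By Lemma 3.2, $\tilde d_z^2+Ct$ and $\tilde d_y^2+Ct$ are supersolutions. So
$$2-\frac{\tilde d_z^2+Ct}s\le u\le-2+\frac{\tilde d_y^2+Ct}s.$$
If $\tau_0\ll a$, it follows that for $t\le\tau_0r^2$,
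$$|u|\le C_L(1+d_x^2/r^2),\qquad u\ge1\text{ on }B_t(z,\tfrac14\sqrt s),\qquad u\le-1\text{ on }B_t(y,\tfrac14\sqrt s).\tag{4.4}$$

**Step 2: its energy.** For a weight $w\ge0$ we have
$$4|hY||\nabla w|\le|\nabla h|^2w+C_0E|\nabla w|^2/w.$$
Put
$$\psi=\frac{\tilde d_x^2}{C_1(2\tau_0r^2-t)}.$$
Since $(\partial_t+\Delta)\tilde d_x^2\ge0$, a large $C_1$, independent of $\tau_0$, gives $(\partial_t+\Delta)\psi\ge(2+2C_0)|\nabla\psi|^2$.

For $j=1,2,3$, let $\zeta_j$ be the cutoff $\phi^-$ of $B(x,4-j)$ at scale $1$. Let $\zeta_0=1_{B(x,4)}$, and put $w_j=\zeta_je^{-\psi}$. By (3.3),
$$(\partial_t+\Delta)w_j+C_0|\nabla w_j|^2/w_j\le Cw_{j-1}\qquad(j=1,2,3).$$
Lemma 4.1 and (3.2) now give
$$\frac d{dt}\int Ew_3\le C\int Ew_2,$$
$$\frac d{dt}\int|X|^2w_2\le-c\int Ew_2+C\int|X|^2w_1,$$
$$\frac d{dt}\int u^2w_1\le-2\int|X|^2w_1+C\int u^2w_0.$$
By (4.4), $\int u^2w_0\,dV_t\le C_Lr^3$. Integrating a positive linear combination of the three inequalities, and using $|X|^2\le E$, we obtain
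$$\int Ew_3\,dV_t\le C\int Ew_0\,dV_0\Big|_{t=0}+C_Lr^3.$$

Fix $\tau_0\le a/(2C_1)$. Then (3.4) shows that at time $0$,
$$w_0\le C_Lr^3\min\{H_s(y,\cdot),H_s(z,\cdot)\}.$$
Moreover, $2s\nabla^2u_0$ is the difference of the two tensors $g+2s\nabla^2\log H$. So the initial integral is at most $C_Lr^3s^{-2}\mathcal D$.

On $B'=B_t(x,3Lr)$ we have $w_3\ge c_L$. Since $\mathcal D\ge s$, we conclude that
$$\int_{B'}\big(\lambda|X|^2+|h|^2\big)dV_t\le C_Lr^{-1}\mathcal D.\tag{4.5}$$

**Step 3: removing $|X|^2$.** The $L^1$ and $L^2$ Poincaré inequalities hold on $B'$ with constant $C_Lr$, by the lower Ricci bound [B]. Let $\bar X$ be the mean of $|X|$ over $B'$. The $L^1$ inequality and (4.4) give $\bar X\ge c_L/r$. The $L^2$ inequality, the bound $\lambda\le C/t$, and (4.5) give
$$\bar X^2\int_{B'}\lambda\le2\int_{B'}\lambda|X|^2+\frac Ct\int_{B'}(|X|-\bar X)^2\le C_L\frac rt\,\mathcal D.$$
Since $B(x,r)\subset B'$, the proposition follows. ∎

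## 5. Finding the two points

By Lemma 3.1(a) and $\lambda\ge1$, there is $C_*$ such that
$$b:=\mathcal LS+C_*\lambda S\quad\text{satisfies}\quad0\le b\le C/t^2.$$
For a constant $\tau\le\tau_0$ to be fixed in Lemma 5.2, define measures on $B(p,10)$ by
$$\beta_r(K)=\int_KS\,dV_0+\int_0^{\tau r^2}\!\!\int_Kb\,dV_t\,dt.$$
They count the initial curvature together with the curvature created later, and they increase with $r$. Also put
$$m(x,r)=r^{-2}\int_0^{\tau r^2}\!\!\int_{B(x,r)}S\,dV_t\,dt,\qquad \sigma(x,r)=r^{-3}\sup_{0<t\le\tau r^2}t\int_{B(x,r)}\lambda\,dV_t.$$
From $\partial_tdV_t=(6-S)dV_t$, the bound $\lambda\le C/t$, and the definition of $\sigma$,
$$m(x,r)\le Cr,\qquad\sigma(x,r)\le C,\qquad\sigma(x,r)\le10^3\sigma(x,10r).\tag{5.1}$$

Proposition 4.2 has the following consequence. If $\nu$ is a measure and $A_1,A_2\subset B(x,Lr)$ are at distance at least $r$, then
$$\sigma(x,r)\min\{\nu(A_1),\nu(A_2)\}\le C_L\int_{B(x,Lr)}D(y,ar^2)\,d\nu(y).\tag{5.2}$$

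Let $\mathcal V(x,r)$ be the ratio of $\mathrm{Vol}_0B(x,r)$ to the volume of an $r$-ball in the model space with $\mathrm{Ric}=-g$. It is nonincreasing in $r$. For $x\in B(p,1)$ and $r\le\delta^2$, call $(x,r)$ **$\delta$-regular** if $\mathcal V(x,r/\delta)\ge1-\delta$, and **$\delta$-singular** otherwise.

### 5.1. Regular scales

**Lemma 5.1.** *For each $\epsilon>0$ there is $\delta>0$ such that every $\delta$-regular pair $(x,r)$ satisfies:*

1. *$tS\le\epsilon$ on $B(x,10r)\times(0,r^2]$.*
2. *For $\epsilon r^2\le t\le r^2$, the metric $r^{-2}g(t)$ has normal coordinates of radius $10$ at $x$, in which it is $\epsilon$-close to Euclidean in $C^1$.*
3. *$\int_0^rD(y,a\rho^2)\,d\rho/\rho\le\epsilon$ for $y\in B(x,10r)$.*

*Proof.* Consider any sequence of flows and $\delta_i$-regular pairs with $\delta_i\to0$. Take any $y_i\in B(x_i,10r_i)$ and $0<t_i\le r_i^2$. By Bishop–Gromov and almost volume rigidity [Co, CC],
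$$(M_i,t_i^{-1}g_i(0),y_i)\to\mathbb R^3.$$
Convergence of heat kernels [D] and (3.4) give $N_{y_i}(t_i)\to0$. With (3.5), this proves 3.

A subsequence of $(t_i^{-1}g_i(t_i),y_i)$ converges smoothly to a complete manifold with $\mathrm{Ric}\ge0$. By (3.1), its asymptotic cone is $\mathbb R^3$. So it is isometric to $\mathbb R^3$ by [Co]. This proves 1 and 2. ∎

**Lemma 5.2.** *One can fix $\tau,\epsilon_0>0$, depending only on $v$, such that properties 1 and 2 with $\epsilon\le\epsilon_0$ imply*
$$m(x,r)\le C\min\big\{\beta_r(B(x,2r)),\ \beta_r(B(x,6r)\setminus B(x,3r))\big\}+10^{-7}m(x,10r).$$

*Proof.* In this proof $C$ is independent of $\tau$. For $K\subset B(x,5r)$, apply (3.2) to $S$ and $\phi^-$, using $\mathcal LS\le b$. For $t\le\tau r^2$ this gives
$$\int_KS\,dV_t\le\beta_r(K_r)+Cm(x,10r).\tag{5.3}$$
Taking $K=B(x,r)$ and integrating in time, we get
$$m(x,r)\le\tau\beta_r(B(x,2r))+C\tau\,m(x,10r).$$

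Now take $K=B(x,5r)\setminus B(x,4r)$. The tensor $G=\frac12Sg-P$ is divergence free by the Bianchi identity. It satisfies $\operatorname{tr}G=S/2$ and $|G|\le CS$.

For $\epsilon r^2\le t\le\tau r^2$, use the coordinates $\xi$ of property 2. By (3.1), $|\xi|$ differs from $d_x/r$ by at most $\frac1{10}$ when $\tau$ is small. So the vector field $Z=\chi(|\xi|-4)\,\xi^i\partial_i$ satisfies
$$\nabla Z=\chi(|\xi|-4)\big(\mathrm{Id}+O(\epsilon)\big)+O(1_K).$$
For small $\epsilon$, the identity $\int\langle G,\nabla Z\rangle\,dV_t=0$ gives
$$\int_{B(x,r)}S\,dV_t\le C\int_KS\,dV_t\qquad(\epsilon r^2\le t\le\tau r^2).\tag{5.4}$$

For earlier times, let $\phi^+$ be the cutoff of $B(x,r)$ at scale $r$, and put $f(t)=\int S\phi^+dV_t$. By (3.2), (3.3) and property 1,
$$f'\ge-(C_*\epsilon/t+C/r^2)f.$$
If $C_*\epsilon\le\frac12$, then $\sqrt t\,e^{Ct/r^2}f(t)$ is nondecreasing. For $\epsilon\le\tau/2$, comparison with the times in $[\tau r^2/2,\tau r^2]$ yields
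$$r^{-2}\int_0^{\epsilon r^2}f\,dt\le C\sqrt{\epsilon/\tau}\;m(x,10r).$$
Together with (5.3) and (5.4), this gives
$$m(x,r)\le C\tau\,\beta_r\big(B(x,6r)\setminus B(x,3r)\big)+C\big(\tau+\sqrt{\epsilon/\tau}\big)m(x,10r).$$
Choose $\tau$ small, and then $\epsilon_0$ small. ∎

From now on $\tau$ is fixed.

### 5.2. Singular scales

This subsection concerns only $g(0)$. A ball of radius $s$ is *$(k,\eta)$-symmetric* if it is within Gromov–Hausdorff distance $\eta s$ of the $s$-ball about a vertex of a cone $\mathbb R^k\times C(Z)$. For $k=1$, the image of the factor $\mathbb R$ is its *approximate axis*.

We use the Neck Structure and Neck Decomposition Theorems of [CJN, Section 2], with $n=3$ and $k=1$. They give the following.

> For small $\eta>0$ and sufficiently small $\eta'>0$, the ball $B(p,1)$ is covered, up to a null set, by countably many pieces $G_i\subset B(x_i,r_i)$ with $\sum r_i\le C(v,\eta,\eta')$. Each piece is of one of two types.
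>
> **(I)** $G_i=B(x_i,r_i)$, and $B(x_i,2r_i)$ is $(2,2\eta)$-symmetric.
>
> **(II)** $G_i=B(x_i,r_i)\setminus\bigcup_{z\in\mathcal C_i}\bar B(z,r_z)$, where $\mathcal C_i\ni x_i$ is closed and carries a measure $\mu_i$. For $z\in\mathcal C_i$ and $r_z\le s\le r_i/\eta'$, the ball $B(z,s)$ is $(1,\eta')$-symmetric. If moreover $B(z,2s)\subset B(x_i,2r_i)$, then its approximate axis lies within $10^{-10}s$ of $\mathcal C_i$, and $s/C\le\mu_i(B(z,s))\le Cs$.

**Lemma 5.3.** *For each $\delta>0$ there are constants $L,C_\delta,r_\delta>0$, depending only on $v$ and $\delta$, and a measure $\nu$ of mass at most $C_\delta$, with the following property. If $x\in B(p,\frac12)$, $r\le r_\delta$, and $(x,r)$ is $\delta$-singular, then $B(x,Lr)$ contains two sets at distance at least $r$, each of $\nu$-measure at least $r/C_\delta$.*

*Proof.* For $y\in G_i$, put $e_y=r_i$ in type (I) and $e_y=d(y,\mathcal C_i)$ in type (II). We claim that for suitable $c_\delta,\eta,\eta'$,
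$$\mathcal V(y,c_\delta e_y)\ge1-\delta/2.\tag{5.5}$$
We use compactness and volume convergence. By [CC], a noncollapsed three-dimensional limit cone that splits off $\mathbb R^2$ is $\mathbb R^3$. This proves (5.5) in type (I).

In type (II), let $z\in\mathcal C_i$ be nearest to $y$, so that $r_z<e_y$. Consider the ball $B(z,10e_y)$ if $e_y\le r_i/100$, and the ball $B(x_i,r_i)$ otherwise. In either case the ball contains $y$, has radius comparable to $e_y$, and has its approximate axis at distance at least $e_y/2$ from $y$.

As $\eta'\to0$, the concentric ball of twice the radius, rescaled, subconverges to a ball in the product of $\mathbb R$ with a two-dimensional cone of angle at least $c$. This space is flat off its axis. So a ball of definite radius about the limit of $y$ is Euclidean. This proves (5.5).

In type (II), restrict $\mu_i$ to the union of the balls $B(z,r_i/10)$ with $z\in\mathcal C_i\cap B(x_i,\frac32r_i)$ and $r_z\le r_i/10$. Boundedly many of the doubled balls cover this union, so the restricted mass is at most $Cr_i$. In type (I) put $\mu_i=0$. Define
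$$\nu=\sum_i\Big(\mu_i+r_i^{-2}\,\mathrm{Vol}_0|_{B(x_i,r_i)}\Big).$$
Its mass is at most $C_\delta$.

Let $(x,r)$ be $\delta$-singular, with $r$ small. By (5.5) and Bishop–Gromov, there is $L_1=L_1(v,\delta)\ge1$ such that $e_y\le L_1r$ whenever $y\in G_i\cap B(x,100r)$. Let $L_2$ be a large multiple of $L_1$. There are three cases.

*Case 1: every piece meeting $B(x,100r)$ has $r_i\le10r$.* The pieces meeting $B(x,r)$ satisfy $\sum r_i^3\ge cr^3$, and hence $\sum r_i\ge cr$. Therefore $\nu(B(x,21r))\ge cr$. The same holds about a point at distance $50r$ from $x$.

*Case 2: some such piece has $10r<r_i\le10L_2r$.* Take two $r$-balls in $B(x_i,r_i)$ whose centers are $3r$ apart. Each has $\nu$-measure at least $cr^3/r_i^2\ge r/C_\delta$.

*Case 3: some such piece has $r_i>10L_2r$.* It must be of type (II). It has a center $z$ within distance $L_1r$ of $G_i\cap B(x,100r)$, with $r_z\le L_1r$. By the two-sided bounds on $\mu_i$, both $B(z,L_1r)$ and $B(z,L_2r)\setminus B(z,2L_1r)$ have measure at least $cr$. ∎

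## 6. Proof of Theorem 2

Let $\epsilon\le\epsilon_0$, and take $\delta$ from Lemma 5.1. Below, constants without a subscript are independent of $\epsilon$ and $\delta$. Take $r_*=r_*(v,\delta)\le\frac1{100}$ small enough for all the preceding statements to apply at scales up to $10r_*$.

For $x_0\in B(p,\frac14)$ and $r_0\le r_*$, put
$$\Phi(x_0,r_0)=\beta_{r_0}(B(x_0,r_0)),\qquad J=\int_0^{r_0}\!\!\int_{B(x_0,3r_0)}\sigma(x,r)\,m(x,r)\,\frac{dV_0(x)\,dr}{r^4}.$$
The flow is smooth up to $t=0$. Hence $J$ is finite and $\Phi$ is bounded, although not yet uniformly.

**Step 1: $\Phi$ is controlled by $J$.** Apply (3.2) to $S$ and the cutoff $\phi^+$ of $B(x_0,r_0)$ at scale $r_0$. Using $S\le C/t$ at the final time, together with (3.3) and (5.1), we get
$$\Phi(x_0,r_0)\le Cr_0+C_*\int_0^{\tau r_0^2}\!\!\int_{B(x_0,2r_0)}\lambda S\,dV_t\,dt.$$
We have $\Box S\le CS/t$, and the geometry is bounded at scale $\sqrt t$. The parabolic mean value inequality therefore gives $S(\cdot,\tau r^2)\le Cr^{-3}m(x,r)$ on $B(x,r/2)$. So
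$$\int_{B(x,r/2)}\lambda S\,dV_{\tau r^2}\le Cr^{-2}\sigma(x,r)\,m(x,r).$$
Substitute $t=\tau r^2$ and average over the centers $x$, using $\mathrm{Vol}_0B(\cdot,r/2)\ge cr^3$. This yields
$$\Phi(x_0,r_0)\le Cr_0+CJ.\tag{6.1}$$

**Step 2: the singular part of $J$.** For a singular pair, (5.1), (5.2) and Lemma 5.3 give
$$\sigma(x,r)\,m(x,r)\le C_\delta\int_{B(x,Lr)}D(y,ar^2)\,d\nu(y).$$
By Fubini's theorem and (3.5), the singular pairs contribute at most
$$C_\delta\int_{B(p,2)}\int_0^{r_0}D(y,ar^2)\,\frac{dr}r\,d\nu(y)\le C_\delta.$$

**Step 3: the regular part of $J$.** For a regular pair, Lemma 5.2, (5.1) and (5.2) with $L=6$ give
$$\sigma(x,r)\,m(x,r)\le C\int_{B(x,6r)}D(y,ar^2)\,d\beta_{r_0}(y)+10^{-4}\sigma(x,10r)\,m(x,10r).$$

For fixed $y$, consider the radii $r\le r_0$ for which $y\in B(x,6r)$ for some regular pair $(x,r)$. Apply property 3 of Lemma 5.1 at such radii approaching their supremum. It shows that the integral of $D(y,ar^2)\,dr/r$ over these radii is at most $\epsilon$. By Fubini's theorem, the first term contributes at most $C\epsilon\,\beta_{r_0}(B(x_0,9r_0))$ to $J$.

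In the second term substitute $r'=10r$. It contributes at most $\frac1{10}J+Cr_0$, where (5.1) bounds the range $r_0\le r'\le10r_0$. Since $J$ is finite, Steps 2 and 3 give
$$J\le C_\delta+C\epsilon\,\beta_{r_0}(B(x_0,9r_0)).\tag{6.2}$$

**Step 4: iteration.** Since $b\le C/t^2$,
$$\beta_{r_0}(B(x_0,9r_0))\le\beta_{r_0/2}(B(x_0,9r_0))+Cr_0.$$
Cover $B(x_0,9r_0)$ by boundedly many balls of radius $r_0/2$ centered in it. Then (6.1) and (6.2) give
$$\Phi(x_0,r_0)\le C_\delta+C\epsilon\sup_{x\in B(x_0,9r_0)}\Phi(x,r_0/2).$$
Fix $\epsilon=\epsilon(v)\le\epsilon_0$ with $C\epsilon\le\frac12$. This fixes $\delta$ and $r_*$ in terms of $v$.

Iterate the last inequality starting from $(p,r_*)$. All centers stay in $B(p,18r_*)\subset B(p,\frac14)$. Since $\Phi$ is bounded, the remainder tends to $0$, and $\Phi(p,r_*)\le2C_\delta$. Therefore
$$\int_{B(p,r_*)}|\mathrm{Rm}|\,dV_0\le C\int_{B(p,r_*)}S\,dV_0\le C\,\Phi(p,r_*)\le C(v).$$
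By the reduction in Section 3.1, this proves Theorem 2. ∎
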